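\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Discrete Subgroups of Classical Groups Containing\\
a Lattice of a Standard Subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an orthogonal or symplectic group, possibly quaternionic, over a
local field of characteristic zero, and let $H$ be the corresponding group of a
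nondegenerate subspace. We prove that if $H$ has rank $\geqslant 6$, then every
discrete Zariski-dense subgroup of $G$ containing a lattice of $H$ is an
arithmetic lattice. For $H=\SO(p,q)$ with $p+q$ odd, rank two is enough, and
this is best possible. The codimension of $H$ is arbitrary and the lattice may
be cocompact. This solves a problem of Nori for these pairs of groups.
\end{abstract}

\section{Introduction}

A discrete subgroup $\Gamma$ of a locally compact group $G$ is a \emph{lattice}
if $G/\Gamma$ carries a finite invariant measure. Lattices in noncompact simple
Lie groups are Zariski dense, but there are many discrete Zariski-dense
subgroups of infinite covolume. In 1983, Nori asked for conditions on an
algebraic subgroup $H\subset G$ which force every discrete Zariski-dense
subgroup of $G$ meeting $H$ in a lattice to be a lattice in $G$ (see
\cite[Problem~1]{CV} and \cite[Question~8.3]{Fisher}). For horospherical $H$ in
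a group of higher rank, the problem was solved by Benoist and Miquel \cite{BM},
following work of Oh \cite{Oh} and others. Chatterji and Venkataramana
\cite{CV} asked whether it suffices that $H$ be simple of rank $\geqslant 2$.
They proved a superrigidity theorem for subgroups $H$ that are large, in the
sense that their isotropy groups on the full flag manifold of $G$ are
noncompact. They also showed that a discrete Zariski-dense subgroup of
$\SL_n(\R)$ containing a finite index subgroup of $\SL_3(\mathbb Z)$ in the
upper left corner is a lattice.\footnote{The summary of \cite{CV} given in
\cite{DGK} includes all the pairs $\SL_m(\R)\subset \SL_n(\R)$, $m>2$, so we
claim no priority for those pairs.} On the other hand, Danciger, Gu\'eritaud
and Kassel \cite{DGK} found counterexamples, in which $H=\SL_m(\R)$ acts by the
symmetric square representation. So the answer depends on the embedding.

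Superrigidity can place $\Gamma$ inside an arithmetic group, but it does not
show that the index is finite. The criteria available for that purpose, such as
\cite{Ven}, need unipotent elements, and a cocompact lattice has none. As far
as we know, the case of cocompact lattices has remained open even for the most
natural embeddings, such as $\SO(3,2)\subset\SO(p,q)$. The purpose of this
paper is to treat these embeddings in arbitrary codimension.

Let $F$ be a local field of characteristic zero. Consider a nondegenerate
symmetric or alternating form over $F$, or a nondegenerate hermitian or
skew-hermitian form over a quaternion division algebra over $F$. Let $G$ be the
associated simply connected group, and let $H\subset G$ be the group of a
nondegenerate subspace. We call $(G,H)$ a \emph{standard pair}. Over $\R$ and
$\C$, up to isogeny, these are the block embeddings in the series $\SO(p,q)$,
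$\SO^*(2m)$, $\Sp_{2m}(\R)$, $\Sp(p,q)$, $\SO_m(\C)$ and $\Sp_{2m}(\C)$.

\begin{maintheorem}
Let $(G,H)$ be a standard pair over $F$. Assume that either
$\mathrm{rank}_F\,H\geqslant 6$, or $F=\R$ and $H=\Spin(p,q)$ with
$p,q\geqslant 2$ and $p+q$ odd. Then every discrete Zariski-dense subgroup of
$G_F$ that contains a lattice of $H_F$ is an arithmetic lattice in $G_F$.
\end{maintheorem}

The condition $p,q\geqslant 2$ cannot be dropped. A lattice of $\SO(p,1)$ has a
nonempty domain of discontinuity on the boundary of hyperbolic $(p+1)$-space,
so Klein's combination theorem enlarges it to a discrete Zariski-dense subgroup
of infinite covolume in $\SO(p+1,1)$. We deduce the Main Theorem from
Theorem~\ref{T:general}, which concerns hermitian forms over any division
algebra with involution. That theorem also applies, for instance, to the
lattices in $\mathrm{SU}(p,q)$, $p,q\geqslant 3$, defined by hermitian forms
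over quadratic extensions. A variant without the discreteness assumption is
Theorem~\ref{T:thin}.

The proof rests on an idea of Erovenko and Rapinchuk \cite{ER}. To establish
bounded generation of isotropic orthogonal groups, they factored integral
transformations as products of four transformations fixing one of two
orthogonal vectors. This is an integral form of a decomposition due to Borovoi
\cite{Bor85}, and it is obtained by applying strong approximation to a quadric
and then to a torsor. In \S\S\ref{S:quadric}--\ref{S:fibers} we adapt their
method to hermitian forms that may be anisotropic over the number field, to
vectors that need not be orthogonal, and to congruence subgroups of arbitrary
level. The result is that arithmetic subgroups of the stabilizers of two
vectors generate a group containing an arithmetic subgroup of the whole group
(Theorems~\ref{T:congruence} and \ref{T:arithmetic}). This replaces the
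criteria based on unipotent elements. To apply it, we need a rational structure
on the ambient space, which is not given in advance. We build one in
\S\S\ref{S:rational}--\ref{S:proof}, adding one vector at a time. The point is
that $\Gamma$ contains elements which move only a plane. Such an element
centralizes a large subgroup of $H$, and discreteness forces this subgroup to
be defined over the number field.

\section{Preliminaries}\label{S:prelim}

Let $K$ be a number field with algebraic closure $\bar K$, let $v_0$ be a place
of $K$, and set $F=K_{v_0}$. We write $\A$ for the ring of adeles of $K$
without the $v_0$-component. For a non-Archimedean place $v$, we write $\oo_v$
and $\pp_v$ for the valuation ring of $K_v$ and its maximal ideal. Subscripts
denote sets of points of varieties and extension of scalars for modules. We fix
a finite-dimensional $K$-algebra $D$ with an involution
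$\delta\mapsto\bar\delta$, of one of the following kinds:
\begin{itemize}
\item a division algebra whose symmetric central elements form the field $K$;
\item $D_0\times D_0^{\mathrm{op}}$ with the exchange involution, where $D_0$
is a central division algebra over $K$;
\item $M_2(K)$ with the symplectic involution.
\end{itemize}
In each case \emph{every nonzero symmetric element of $D$ is invertible}. Let
$d$ be the degree of $D$ over its center.

Let $\mathcal R$ be a semisimple ring with involution in which $2$ is
invertible and which has no proper nonzero ideal stable under the involution.
The examples we need are $D_E$, for a field $E\supset K$, and the reductions of
an order of $D$ at almost all places. A \emph{hermitian module} is a finitely
generated right $\mathcal R$-module with a hermitian form $(\cdot|\cdot)$,
linear in the second variable. We set $f(x)=(x|x)$. A hermitian module is
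\emph{regular} if it is free and nondegenerate, and a vector $x$ is
\emph{regular} if $f(x)$ is invertible. A \emph{hyperbolic plane} is the span
of a \emph{hyperbolic pair} $h_1,h_2$, that is, a pair with $f(h_1)=f(h_2)=0$
and $(h_1|h_2)=1$. The \emph{index} $i(N)$ is the largest number of mutually
orthogonal hyperbolic planes in $N$. For a module $N$ over $D$ we put
$i_F(N)=i(N_F)$. Witt's theorem holds in this setting: an injective
form-preserving homomorphism from a submodule of a nondegenerate module $N$
into $N$ extends to an isometry of $N$ (see \cite{First}).

\begin{lemma}\label{L:witt}
Let $N\neq0$ be a nondegenerate hermitian $\mathcal R$-module.
\begin{enumerate}
\item[(i)] The function $f$ is not identically zero on $N$.
\item[(ii)] If $i(N)\geqslant 1$, then $f$ takes every symmetric value, and
every vector of $N$ lies in a hyperbolic plane.
\item[(iii)] The orthogonal complement of a hyperbolic plane, or of a regular
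vector, has index $\geqslant i(N)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $f=0$, then all values of the form are skew-symmetric. Their sums form a
nonzero ideal stable under the involution, so $1$ is skew-symmetric, which is
absurd.

(ii) For a hyperbolic pair $h_1,h_2$ and a symmetric $\alpha$ we have
$f(h_1+h_2\alpha/2)=\alpha$. Given $x\in N$, choose an idempotent $\epsilon$
such that $(1-\epsilon)\mathcal R$ is the annihilator of $x$. Then
$x\xi\mapsto (h_1\epsilon+h_2f(x)/2)\xi$ is well defined, injective and
form-preserving, and we apply Witt's theorem.

(iii) All hyperbolic planes are conjugate by Witt's theorem, which gives the
first case. The second follows from the first and (ii).
\end{proof}

For a nondegenerate module $N$ over $D_E$, let $U(N)$ be its isometry group.
Let $G(N)$ be the associated spin, symplectic or special unitary group over
$E$. If $N$ is regular of rank $r$, then $G(N)$ is a form of $\Spin_{rd}$,
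$\Sp_{rd}$ or $\SL_{rd}$. For $r\geqslant 2$ it is semisimple and simply
connected, except that it is a torus when $r=2$ and $D=K$. If $N$ is a
nondegenerate submodule of $N'$, then $G(N)$ is the pointwise stabilizer of
$N^\perp$ in $G(N')$.

\begin{lemma}\label{L:transitive}
Let $E\supset K$ be algebraically closed or local, and let $N$ be a regular
$D_E$-module with $i(N)\geqslant 2$. For every invertible symmetric $\alpha$,
the group $G(N)_E$ is transitive on $\{w\in N\mid f(w)=\alpha\}$.
\end{lemma}

\begin{proof}
Fix such a vector $w$, and a hyperbolic plane $\mathcal H\subset w^\perp$. By
Witt's theorem, $U(N)_E$ is transitive. Suppose that $E$ is algebraically
closed or $E=\R$. The quotient of $U(N)_E$ by the image of $G(N)_E$ is then
detected by the determinant (reduced norm) and, for the groups
$\mathrm O(p,q)$, by the spinor norm. These invariants take all their values on
$U(\mathcal H)_E$, which fixes $w$, and the claim follows. If $E$ is
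non-Archimedean, the claim follows from the algebraically closed case and
Kneser's theorem $H^1(E,G(w^\perp))=1$ \cite[Thm.~6.4]{PR}.
\end{proof}

Over an algebraically closed field, a regular module of rank $r$ has index
$\lfloor r/2\rfloor$. So in that case the lemma applies whenever
$r\geqslant4$.

\begin{lemma}\label{L:generic}
Let $M$ be a regular $D$-module, $a\in M$ a regular vector, and $N\subset M$ a
regular submodule of rank $\geqslant 4$. Assume that the orthogonal projection
$a_N$ of $a$ to $N$ is regular. Then the set of $g\in G(N)$ for which
$\langle a,ga\rangle$ is regular of rank two is Zariski open and nonempty.
\end{lemma}

\begin{proof}
Let $\lambda\in\bar K$. By Lemmas~\ref{L:witt} and \ref{L:transitive}, there is
$g\in G(N)_{\bar K}$ with $ga_N-a_N\lambda$ orthogonal to $a_N$. Then
$(a|ga)=f(a)+(\lambda-1)f(a_N)$. The vectors $a-ga$ and $a+ga$ are orthogonal,
and $f$ takes on them the values $2(1-\lambda)f(a_N)$ and
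$4f(a)+2(\lambda-1)f(a_N)$. Both are invertible for all but finitely many
$\lambda$.
\end{proof}

Let $N$ be a regular $D$-module. A \emph{congruence subgroup} of $G(N)$ is a
group $G(N)_K\cap\Omega$, where $\Omega\subset G(N)_\A$ is an open subgroup
whose projection to the non-Archimedean places is compact. An \emph{arithmetic
subgroup} is a subgroup of $G(N)_K$ commensurable with a congruence subgroup.
These are the $S$-arithmetic subgroups, where $S$ consists of $v_0$ and the
Archimedean places.

If $N$ has rank $\geqslant 3$ and $i_F(N)\geqslant1$, then $G(N)$ has no
$F$-anisotropic factor. Indeed, it is absolutely almost simple unless $D=K$ and
the rank is four, and in that case it becomes $\SL_2$ of a quadratic \'etale
algebra over $F$. Hence its arithmetic subgroups are Zariski dense by the Borel
density theorem, and the following known result applies to it.

\begin{proposition}\label{P:approx}
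Let $G$ be a semisimple simply connected $K$-group with no $F$-anisotropic
factor. Let $X$ be a homogeneous space of $G$ whose geometric stabilizers are
trivial, or connected, semisimple and simply connected. If
$X_{K_v}\neq\emptyset$ for all places $v$, then $X_K$ is nonempty and dense in
$X_\A$.
\end{proposition}

For $X=G$ this is the strong approximation theorem \cite[Thm.~7.12]{PR}. The
existence of a $K$-point is proved in \cite[\S7]{Bor93}, and the density
statement in \cite[Appendix]{ER}.

\section{The quadric $Q_s$}\label{S:quadric}

In this section and the next, $M$ is a regular $D$-module of rank
$n\geqslant 6$. We fix regular vectors $a,b\in M$ such that
$\langle a,b\rangle$ is regular of rank two and
\[
i_F(a^\perp)\geqslant 2,\qquad i_F(b^\perp)\geqslant 2 .
\]
Put $\kappa=(a|b)$, $T=\langle a,b\rangle^\perp$, and
\[
G=G(M),\qquad A=G(a^\perp),\qquad B=G(b^\perp),\qquad C=A\cap B=G(T).
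\]
Choose a regular vector $e\in T$ and set $N_0=\langle b,e\rangle^\perp$. By
Lemma~\ref{L:witt}(iii), both $T$ and $N_0$ have positive index over $F$. The
projection $a_0$ of $a$ to $b^\perp$ is a regular vector of $N_0$.

Consider the varieties
\begin{align*}
X_A&=\{t\mid (a|t)=\kappa,\ f(t)=f(b)\},\\
X_B&=\{s\mid (s|b)=\kappa,\ f(s)=f(a)\}.
\end{align*}
Lemma~\ref{L:transitive}, applied to $a^\perp$ and $b^\perp$, shows that the
orbit maps of $b$ and $a$ give isomorphisms $A/C\simeq X_A$ and
$B/C\simeq X_B$, and that $A_F$ and $B_F$ are transitive on the $F$-points. For
a vector $s$ with $f(s)=f(a)$, set
\[
Q_s=\{t\mid (a|t)=(s|t)=\kappa,\ f(t)=f(b)\}\subset X_A .
\]
We call $g\in G$ \emph{generic} if $s=ga$ has the following properties:
\begin{enumerate}
\item[(G1)] $(e|s)$ is invertible;
\item[(G2)] $\langle a,s\rangle$ is regular of rank two;
\item[(G3)] $\beta=f(b)-f(t_0)$ is invertible, where $t_0$ is the unique vector
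of $\langle a,s\rangle$ with $(a|t_0)=(s|t_0)=\kappa$.
\end{enumerate}

\begin{lemma}\label{L:quadric}
The generic elements form a nonempty Zariski-open subset $G_0\subset G$. If
$g\in G_0$ and $s=ga$, then $Q_s\neq\emptyset$. If in addition $g\in G_K$, then
$(Q_s)_F\neq\emptyset$, and $Q_s$ is a homogeneous space of the kind described
in Proposition~\ref{P:approx}.
\end{lemma}

\begin{proof}
Over $\bar K$, every $s$ with $f(s)=f(a)$ has the form $ga$. Condition (G1)
holds for a suitable $s\in e+e^\perp$. Next take $s\in a\lambda+a^\perp$ with
$\lambda\in\bar K$, $\lambda\neq\pm1$. Then (G2) holds, and
\[
t_0=(a+s)f(a)^{-1}\kappa\,(1+\lambda)^{-1},\qquad
\beta=f(b)-2(1+\lambda)^{-1}\bar\kappa f(a)^{-1}\kappa .
\]
So (G3) holds for all but finitely many $\lambda$. Since $G$ is irreducible,
$G_0\neq\emptyset$.

Translation by $t_0$ identifies $Q_s$ with $\{t'\in N_s\mid f(t')=\beta\}$,
where $N_s=\langle a,s\rangle^\perp$ has rank $n-2\geqslant 4$. This is a
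homogeneous space of $G(N_s)$. Its stabilizers are the groups of regular
modules of rank $\geqslant 3$, hence semisimple and simply connected. Finally,
$N_s$ is the complement of a regular vector in $a^\perp$. So for $g\in G_K$ we
have $i_F(N_s)\geqslant 1$, and therefore $(Q_s)_F\neq\emptyset$.
\end{proof}

Fix an order $\mathcal D\subset D$ stable under the involution, and the
$\mathcal D$-lattice $L$ spanned by a basis of $M$. For a subgroup of $G$, its
$\oo_v$-points are the $K_v$-points that preserve $L_v$. We call a
non-Archimedean place $v\neq v_0$ \emph{good} if the following hold.
\begin{itemize}
\item The place $v$ is nondyadic, and $\mathcal D_v$ is an Azumaya algebra
whose center is \'etale over $\oo_v$.
\item The lattice $L_v$ is unimodular and contains $a,b,e$, and $f(a)$, $f(b)$,
$f(e)$, $f(a_0)$ are units of $\mathcal D_v$.
\item The groups $A_{\oo_v}$ and $B_{\oo_v}$ are transitive on $X_A\cap L_v$
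and $X_B\cap L_v$.
\item The group $G(N_0)_{\oo_v}$ maps onto the rational points of the group
associated with the reduction of $N_0\cap L$ modulo $\pp_v$.
\end{itemize}
Almost all places are good. For the last two conditions this follows from
Hensel's lemma and Lang's theorem, since $C$ is connected. Vectors of $L_v$ are
\emph{independent modulo $\pp_v$} if their reductions form a basis of a free
submodule over $\mathcal R_v=\mathcal D_v/\pp_v\mathcal D_v$.

\begin{lemma}\label{L:local}
Let $v$ be good, and let $s\in L_v$ satisfy $f(s)=f(a)$.
\begin{enumerate}
\item[(i)] There is $z\in G(N_0)_{\oo_v}$ such that $a$ and $zs$ are
independent modulo $\pp_v$. If $(e|s)$ is a unit, then every
$z\in G(N_0)_{\oo_v}$ has this property.
\item[(ii)] If $a$ and $s$ are independent modulo $\pp_v$, then
$Q_s\cap L_v\neq\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work modulo $\pp_v$. By Morita equivalence and the classification of forms
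over finite fields, a regular $\mathcal R_v$-module of rank $\geqslant 3$
contains a hyperbolic plane.

(i) Consider a relation $a\eta+(zs)\xi=0$. Since $f(a)=f(zs)$ is a unit, each
of $\eta,\xi$ vanishes if the other does. If $(e|s)$ is a unit, then pairing
with $e$ gives $\xi=0$.

In general, the component of $s$ in $N_0$ lies in a hyperbolic plane of $N_0$
by Lemma~\ref{L:witt}(ii). The complement of $a_0$ in $N_0$ has rank
$\geqslant3$, so it also contains a hyperbolic plane. The hyperbolic pairs in
$N_0$ form a homogeneous space of $G(N_0)$. Its stabilizers are the groups of
regular modules of rank $\geqslant 2$, and so are connected. By Lang's theorem,
some $z\in G(N_0)_{\oo_v}$ takes the first plane to the second modulo $\pp_v$.
Then $(a_0|zs)=0$, and pairing the relation with $a_0$ gives $f(a_0)\eta=0$.
Thus $\eta=0$.

(ii) The component of $s$ in $a^\perp$ lies in a hyperbolic plane of $a^\perp$,
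whose complement in $a^\perp$ has rank $\geqslant 3$. Hence there is a
hyperbolic pair $h_1,h_2$ orthogonal to both $a$ and $s$. By independence, we
can find $t_1$ with $(a|t_1)=(s|t_1)=\kappa$, and we may take it orthogonal to
$h_1$ and $h_2$. Then
\[
t=t_1+h_1+h_2\,(f(b)-f(t_1))/2
\]
satisfies the equations of $Q_s$ modulo $\pp_v$. As $(h_2|t)=1$, the vectors
$a,s,t$ are independent. So the differential
\[
x\mapsto\bigl((a|x),\ (s|x),\ (t|x)+(x|t)\bigr)
\]
of these equations maps onto
$\mathcal R_v\times\mathcal R_v\times\mathrm{Sym}(\mathcal R_v)$. Hensel's
lemma now lifts $t$ to a point of $Q_s\cap L_v$.
\end{proof}

\section{Fibers of the morphism $\mu$}\label{S:fibers}

Let $P=A\times B\times A$, and define $\mu\colon P\to G$ by $\mu(x,y,u)=xyu$.
For $g\in G$ and $s=ga$, there is a morphism
\[
\phi\colon\mu^{-1}(g)\to Q_s,\qquad \phi(x,y,u)=xb .
\]
Indeed, $(a|xb)=\kappa$ and $(s|xb)=(ya|b)=\kappa$. Conversely, the points of
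$\phi^{-1}(t)$ are obtained as follows. Choose $x\in A$ with $xb=t$. Then
$x^{-1}s\in X_B$, so we can choose $y\in B$ with $ya=x^{-1}s$, and
$u=(xy)^{-1}g$ lies in $A$.

Thus $\phi$ is the composite of two $C$-torsors, pulled back from $A\to X_A$
and $B\to X_B$. In particular, it is smooth and surjective. Each of its fibers
is a torsor under $C\times C$, for the action
\[
(k_1,k_2)\cdot(x,y,u)=(xk_1^{-1},\,k_1yk_2^{-1},\,k_2u).
\]
For $g\in G_K$, the same construction shows that $\phi$ is surjective on
$F$-points. It also shows that if $v$ is good and $g\in G_{\oo_v}$, then every
$t\in Q_s\cap L_v$ is the image of a point of $P_{\oo_v}$. By
Lemma~\ref{L:quadric}, the image of $\mu$ contains $G_0$, so $\mu$ is dominant.

Let $\Sigma$ be a nonempty finite set of places, not containing $v_0$, such
that all places outside $\Sigma'=\Sigma\cup\{v_0\}$ are good.

\begin{proposition}\label{P:fibers}
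Let $g\in G_K$ be generic, and let $\mathcal P_v\subset P_{K_v}$,
$v\in\Sigma$, be open sets with $g\in\mu(\mathcal P_v)$. Assume that for all
$v\notin\Sigma'$ we have $g\in G_{\oo_v}$, and $a$ and $ga$ are independent
modulo $\pp_v$. Then $\mu^{-1}(g)$ has a $K$-point that lies in $\mathcal P_v$
for $v\in\Sigma$ and in $P_{\oo_v}$ for $v\notin\Sigma'$.
\end{proposition}

\begin{proof}
Let $s=ga$. Since $\phi$ is smooth, the set
$\mathcal Q_v=\phi(\mu^{-1}(g)\cap\mathcal P_v)$ is a nonempty open subset of
$(Q_s)_{K_v}$ for $v\in\Sigma$. For $v\notin\Sigma'$, the set
$\mathcal Q_v=Q_s\cap L_v$ is nonempty by Lemma~\ref{L:local}(ii). By
Lemma~\ref{L:quadric} and Proposition~\ref{P:approx}, there is $t\in(Q_s)_K$
that lies in $\mathcal Q_v$ for all $v\neq v_0$. The torsor $\phi^{-1}(t)$ then
has an $F$-point, a point in $\mathcal P_v$ for each $v\in\Sigma$, and a point
in $P_{\oo_v}$ for each $v\notin\Sigma'$. It remains to apply
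Proposition~\ref{P:approx} to this torsor.
\end{proof}

\begin{theorem}\label{T:congruence}
Let $\Delta_A$ and $\Delta_B$ be congruence subgroups of $A$ and $B$. Then the
group $\Gamma_0$ that they generate contains a congruence subgroup of $G$.
\end{theorem}

\begin{proof}
Enlarge $\Sigma$ and shrink $\Delta_A$ so that $\Delta_A$ is defined by open
subgroups $\Omega_{A,v}\subset A_{K_v}$ for $v\in\Sigma$ and by $A_{\oo_v}$ for
$v\notin\Sigma'$. Do the same for $\Delta_B$. Let $P_0\subset\mu^{-1}(G_0)$ be
the set of points where the differential of $\mu$ is surjective. It is Zariski
open and dense, because $\mu$ is dominant. For $v\in\Sigma$, the set
\[
\mathcal P_v=(P_0)_{K_v}\cap(\Omega_{A,v}\times\Omega_{B,v}\times\Omega_{A,v})
\]
is therefore open and nonempty, and so is $\mathcal G_v=\mu(\mathcal P_v)$. Put
\[
\mathcal U=\prod_{v\in\Sigma}\mathcal G_v\times
\prod_{v\notin\Sigma'}G_{\oo_v}\subset G_\A .
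\]
We claim that
\begin{equation}\label{E:four}
G_K\cap\mathcal U\subset\Delta_B\Delta_A\Delta_B\Delta_A .
\end{equation}

Let $g\in G_K\cap\mathcal U$. Then $g$ is generic, so $(e|ga)$ is a unit at all
but finitely many $v\notin\Sigma'$. At each exceptional place, choose $z_v$ as
in Lemma~\ref{L:local}(i). By strong approximation, there is $z\in G(N_0)_K$
with the following properties. It is integral outside $\Sigma'$, it is
congruent to $z_v$ modulo $\pp_v$ at the exceptional places, and at each
$v\in\Sigma$ it is so close to $1$ that $z\in\Omega_{B,v}$ and
$zg\in\mathcal G_v$. Then $z\in\Delta_B$, and $a$ and $zga$ are independent
modulo $\pp_v$ for \emph{all} $v\notin\Sigma'$. Proposition~\ref{P:fibers}
gives $zg\in\Delta_A\Delta_B\Delta_A$, which proves \eqref{E:four}.

By \eqref{E:four} and strong approximation, the closure $\Omega$ of $\Gamma_0$
in $G_\A$ contains $\mathcal U$, so it is an open subgroup. If
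$g\in G_K\cap\Omega$, then the open set $g\,\mathcal U\subset\Omega$ contains
some $\gamma\in\Gamma_0$. We have
$g^{-1}\gamma\in G_K\cap\mathcal U\subset\Gamma_0$, whence $g\in\Gamma_0$. So
$\Gamma_0=G_K\cap\Omega$.
\end{proof}

With one more hyperbolic plane, we can handle all arithmetic subgroups without
knowing the congruence subgroup property. The first step of the proof is a
version of Kneser's result on orbits of normal subgroups \cite{Kneser}.

\begin{theorem}\label{T:arithmetic}
Assume that $i_F(a^\perp)\geqslant3$ and $i_F(b^\perp)\geqslant 3$, and let
$\Lambda_A$ and $\Lambda_B$ be arithmetic subgroups of $A$ and $B$. Then the
group $\Gamma_0$ that they generate contains an arithmetic subgroup of $G$.
\end{theorem}

\begin{proof}
We may assume that $\Lambda_A$ and $\Lambda_B$ are normal subgroups of finite
index in congruence subgroups $\Delta_A$ and $\Delta_B$. The congruence
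subgroup $\Delta=\Delta_A\cap\Delta_B$ of $C$ then normalizes $\Lambda_A$,
$\Lambda_B$ and $\Gamma_0$.

Let $w$ be the projection of $b$ to $a^\perp$. The complement of $w$ in
$a^\perp$ is $T$, and $i_F(T)\geqslant 2$. By Lemma~\ref{L:generic} and Zariski
density, there is $\lambda\in\Lambda_A$ such that $\langle w,\lambda w\rangle$
is regular of rank two. The group $\Lambda_A\Delta$ contains $\Delta$ and
$\lambda\Delta\lambda^{-1}$. Theorem~\ref{T:congruence}, applied to the module
$a^\perp$ of rank $\geqslant 6$ and the vectors $w$ and $\lambda w$, shows that
$\Lambda_A\Delta$ contains a congruence subgroup of $A$. Likewise,
$\Lambda_B\Delta$ contains a congruence subgroup of $B$. By
Theorem~\ref{T:congruence} again, $\Gamma_0\Delta$ contains a congruence
subgroup of $G$. Finally,
$[\Gamma_0\Delta:\Gamma_0]\leqslant[\Delta:\Delta\cap\Lambda_A]<\infty$.
\end{proof}

\section{Rational submodules}\label{S:rational}

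From now on, $V$ is a nondegenerate hermitian $D_F$-module, not necessarily
free, and $\Gamma$ is a subgroup of $G(V)_F$. A \emph{rational submodule} of
$V$ is a free $D$-submodule $W$ of finite rank on which the form takes values
in $D$ and is nondegenerate. The map $W_F\to V$ then preserves a nondegenerate
form, so it is injective. Thus we can regard $G(W)_K$ as a subgroup of
$G(V)_F$.

We say that $W$ is \emph{full} if $\Gamma$ contains an arithmetic subgroup of
$G(W)$, and \emph{congruence full} if it contains a congruence subgroup. Both
properties pass to regular submodules of $W$ and to the translates $\gamma W$,
$\gamma\in\Gamma$.

Fix a non-Archimedean place $v_1\neq v_0$. A regular $D$-module $\Pi$ of rank
two is an \emph{admissible plane} if $\Pi_F$ is a hyperbolic plane and, in the
case $D=K$, the space $\Pi_{K_{v_1}}$ is anisotropic. Over a local field, the
isometry class of a regular module does not change under a small perturbation
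of its Gram matrix. Hence admissibility is an open condition on a basis of
$\Pi$, for the topology defined by $v_0$ and $v_1$. Every nondegenerate ternary
quadratic space over $K_{v_1}$ contains an anisotropic plane. So weak
approximation gives the following.

\begin{lemma}\label{L:planes}
Let $N$ be a regular $D$-module of rank $\geqslant 3$. Any basis of a
hyperbolic plane in $N_F$ is a limit of bases of admissible planes in
$N$.\qed
\end{lemma}

\begin{lemma}\label{L:support}
If $\Pi\subset V$ is a full admissible plane, then there is
$c\in\Gamma\cap G(\Pi)_K$ such that $(c-1)V=\Pi_F$.
\end{lemma}

\begin{proof}
We need $c-1$ to be invertible on $\Pi$. If $D=K$, then $G(\Pi)$ is the norm
one torus of a quadratic field extension in which $v_0$ splits. By Dirichlet's
unit theorem, its arithmetic subgroups contain elements of infinite order, and
any such element will do.

Otherwise $G(\Pi)$ is semisimple. The Zariski closure of an arithmetic subgroup
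contains every $K$-simple factor that is $F$-isotropic, and hence every
$F$-split torus. One such torus multiplies the vectors of a hyperbolic pair by
mutually inverse scalars. So the Zariski-open condition that $c-1$ be
invertible is satisfied somewhere on the closure, and therefore on the subgroup
itself.
\end{proof}

Discreteness of $\Gamma$ enters only through the next two statements.

\begin{lemma}\label{L:lattice}
Let $\Gamma$ be discrete, and let $W$ be full, of rank $\geqslant 5$, with
$i_F(W)\geqslant1$. Then the arithmetic subgroups of $G(W)$ are lattices in
$G(W)_F$. They are cocompact if $F$ is non-Archimedean.
\end{lemma}

\begin{proof}
Suppose that $G(W)$ is isotropic at an Archimedean place $v\neq v_0$. By strong
approximation with respect to $v$, its congruence subgroups are dense in
$G(W)_F$. Their subgroups of finite index are then not discrete, a
contradiction. So $G(W)_{K_v}$ is compact at all such $v$, and the lemma
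follows from reduction theory \cite[Thm.~5.7]{PR}.
\end{proof}

\begin{proposition}\label{P:rational}
Let $\Gamma$ be discrete, and let $W$ be full, of rank $m\geqslant 5$, with
$i_F(W)\geqslant 2$. Let $\pi\colon V\to W_F$ be the orthogonal projection.
Suppose that $c\in\Gamma$ is such that $R=\pi((c-1)V)$ is a hyperbolic plane.
Then $R$ and its orthogonal complement $T$ in $W_F$ are defined over $K$, that
is, they are spanned by their intersections with $W$.
\end{proposition}

\begin{proof}
Let $\Lambda\subset\Gamma$ be an arithmetic subgroup of $G(W)$, and let $Z$ be
the centralizer of $c$ in $G(W)_F$. The set $\Lambda Z$ is closed, since it is
the preimage of a subset of the discrete group $\Gamma$ under the map
$h\mapsto hch^{-1}$.

The module $T$ is orthogonal to $(c-1)V$, so $c$ fixes it pointwise. Therefore
the commutator of $c$ with any element of $G(T)$ acts trivially on $V$. As
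$G(T)$ is connected, it commutes with $c$. Note that $T$ has rank
$m-2\geqslant 3$ and positive index, so $G(T)$ has no $F$-anisotropic factor.

We claim that there is a closed subgroup $Z_1$, with
$G(T)_F\subset Z_1\subset Z$, in which $\Lambda\cap Z_1$ is a lattice. If $F$
is non-Archimedean, then $\Lambda$ is cocompact by Lemma~\ref{L:lattice}, and
we take $Z_1=Z$. If $F$ is Archimedean, then $G(T)_F$ is connected and
generated by unipotent one-parameter subgroups. By Ratner's theorem
\cite{Ratner}, the closure of $\Lambda G(T)_F$ is $\Lambda Z_1$ for a closed
connected subgroup $Z_1\supset G(T)_F$ in which $\Lambda\cap Z_1$ is a lattice.
Since $Z_1\subset\Lambda Z$ and $\Lambda$ is countable, Baire's theorem gives
$Z_1\subset Z$.

Let $J$ be the Zariski closure of $\Lambda\cap Z_1$. It is a $K$-subgroup of
$G(W)$. By the Borel density theorem, in its form for arbitrary closed
subgroups (see \cite[Ch.~II]{Margulis}), $J$ contains all unipotent
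one-parameter subgroups of $Z_1$. Hence $J\supset G(T)$. On the other hand, $J$
commutes with $c$ and $\pi$, so it preserves $R$ and $T$.

Extend scalars to an algebraic closure $\bar F$ of $F$, and decompose
$1\in D_{\bar F}$ into primitive orthogonal idempotents. This splits
$T_{\bar F}$ into $J$-submodules of dimension $(m-2)d$, and $R_{\bar F}$ into
$J$-submodules of dimension $2d$. The former are irreducible, because each is
the natural module of $G(T)$ or its dual. As $m-2>2$, the space $T_{\bar F}$ is
the sum of all irreducible $J$-submodules of $W_{\bar F}$ of dimension
$(m-2)d$. It is therefore stable under $\mathrm{Aut}(\bar F/K)$. So $T$ is
defined over $K$, and then so is $R$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

Call a rational submodule $W\subset V$ a \emph{block} for $\Gamma$ if one of
the following holds:
\begin{enumerate}
\item[(B1)] $W$ is full and $i_F(W)\geqslant 3$;
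\item[(B2)] $W$ is congruence full, of rank $\geqslant 5$, and
$i_F(W)\geqslant 2$.
\end{enumerate}

\begin{proposition}\label{P:step}
Let $\Gamma\subset G(V)_F$ be discrete and Zariski dense, and let $W$ be a
block with $W_F\neq V$. Then $W$ is contained in a block of larger rank.
\end{proposition}

\begin{proof}
Let $\pi\colon V\to W_F$ be the orthogonal projection, and put $\pi'=1-\pi$.

\smallskip
\emph{Step 1. There is $c\in\Gamma$ such that $I=(c-1)V$ and $R=\pi(I)$ are
hyperbolic planes, and $f$ is not identically zero on $\pi'(I)$.}

Fix a hyperbolic pair $h_1,h_2\in W_F$. For $\gamma\in G(V)$, let $\theta$ be
the restriction of $\pi\gamma$ to $W_F$. Consider the following Zariski-open
conditions on $\gamma$:
\begin{enumerate}
\item[(a)] $\theta$, $(h_1|\theta^{-1}h_2)$ and $(\theta h_1|h_2)$ are
invertible;
\item[(b)] $f(\pi'\gamma h_1)\neq0$.
\end{enumerate}
Condition (a) holds for $\gamma=1$. By Lemma~\ref{L:witt}(i), there is
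$y\in W_F^\perp$ with $f(y)\neq0$. The map $x\mapsto y(h_2|x)-h_2(y|x)$ is
skew-adjoint and nilpotent. Its exponential lifts to an element $\gamma$ of
$G(V)$ with $\pi'\gamma h_1=y$, and this element satisfies (b). As $G(V)$ is
irreducible, some $\gamma\in\Gamma$ satisfies both conditions.

By (a), the modules $\langle h_1,\theta^{-1}h_2\rangle$ and
$\langle\theta h_1,h_2\rangle$ are hyperbolic planes. Apply
Lemma~\ref{L:planes} to the first of them. We obtain an admissible plane
$\Pi\subset W$ such that $\theta(\Pi_F)$ is a hyperbolic plane and $f$ is not
identically zero on $\pi'\gamma(\Pi_F)$. Lemma~\ref{L:support}, applied to
$\gamma\Pi$, gives the required $c$, with $I=\gamma\Pi_F$.

\smallskip
\emph{Step 2. Choice of a new vector.}

Let $T$ be the complement of $R$ in $W_F$. By Proposition~\ref{P:rational},
$W=T_0\perp R_0$, where $T_0=T\cap W$ and $R_0=R\cap W$. The module $T_0$ is
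regular of rank $\geqslant 3$, and $i_F(T_0)\geqslant 1$. The kernel of $c-1$
is $I^\perp$. It contains $T$, and it meets $R$ trivially, since a vector of
$R$ orthogonal to $I$ is orthogonal to $\pi(I)=R$. Comparing dimensions, we get
$(c-1)R=I$. So the polynomial map
\[
r\mapsto f(\pi'cr)=f(\pi'(c-1)r)
\]
is not zero on $R$. As $R_0$ is Zariski dense in $R$, we can choose a regular
vector $r\in R_0$ such that $x=cr$ satisfies $f(\pi'x)\neq0$. The module
\[
N=T_0\perp xD
\]
is a regular submodule of $cW$, so it is full.

\smallskip
\emph{Step 3. The vector $\pi x$ belongs to $W$.}

By Lemma~\ref{L:planes}, there are $t_1,t_2\in T_0$ that span an admissible
plane. Take $\varepsilon\in K^\times$ sufficiently close to $0$ at $v_0$ and
$v_1$. Then $\Pi'=\langle t_1+x\varepsilon,t_2\rangle\subset N$ is a full
admissible plane, and
\[
R'=\pi(\Pi'_F)=\langle t_1+(\pi x)\varepsilon,\ t_2\rangle_F
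\]
is a hyperbolic plane. By Lemma~\ref{L:support} and
Proposition~\ref{P:rational}, $R'$ is defined over $K$. Now $\pi x$ is
orthogonal to $T_0$. Hence the orthogonal projection
$R'\to\langle t_1,t_2\rangle_F$ is an isomorphism defined over $K$, and it
takes $t_1+(\pi x)\varepsilon$ to $t_1$. It follows that $\pi x\in W$.

\smallskip
\emph{Step 4. The larger block.}

Put $a=\pi'x$. By Steps 2 and 3, $f(a)=f(x)-f(\pi x)$ is a nonzero symmetric
element of $D$, so it is invertible. Thus $M=W\perp aD$ is a rational submodule
of rank $\geqslant6$, and it contains $N$. The projection of $a$ to $N$ is the
regular vector $xf(x)^{-1}f(a)$. The group $\Gamma\cap G(N)_K$ is Zariski dense
in $G(N)$. By Lemma~\ref{L:generic}, it contains an element $g$ such that
$\langle a,b\rangle$ is regular of rank two, where $b=ga$. The complements of
$a$ and $b$ in $M$ are the blocks $W$ and $gW$. Therefore $M$ is a block, by
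Theorem~\ref{T:arithmetic} in case (B1) and by Theorem~\ref{T:congruence} in
case (B2).
\end{proof}

\begin{theorem}\label{T:general}
Let $\Gamma\subset G(V)_F$ be a discrete Zariski-dense subgroup which has a
block $W$. Then there is a rational submodule $M\supset W$ such that $M_F=V$
and $\Gamma$ is commensurable with an arithmetic subgroup of $G(M)$. In
particular, $\Gamma$ is a lattice in $G(V)_F$.
\end{theorem}

\begin{proof}
Let $M\supset W$ be a block of maximal rank. Then $M_F=V$ by
Proposition~\ref{P:step}. By Lemma~\ref{L:lattice}, $\Gamma$ contains an
arithmetic subgroup of $G(M)$ which is a lattice in $G(V)_F$. Since $\Gamma$ is
discrete, this subgroup has finite index in $\Gamma$.
\end{proof}

When the rational structure is given in advance, discreteness is not needed.
The next statement therefore also applies to subgroups of arithmetic lattices
in products of several groups.

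\begin{theorem}\label{T:thin}
Let $M$ be a regular $D$-module, and let $\Gamma\subset G(M)_K$ be a
Zariski-dense subgroup which has a block $W\subset M$. Then $\Gamma$ contains
an arithmetic subgroup of $G(M)$.
\end{theorem}

\begin{proof}
Repeat the proof of Proposition~\ref{P:step} with $V=M_F$. Now $\pi$ and all
elements of $\Gamma$ are defined over $K$. So the two conclusions drawn from
Proposition~\ref{P:rational} hold automatically, and the larger block lies in
$M$. By induction, $M$ is a block.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\mathcal A$ be the endomorphism algebra of the space defining $G$, with
its adjoint involution $\tau$. Let $\epsilon\in\mathcal A$ be the orthogonal
projection onto the subspace defining $H$. Then $H$ is the group associated
with $(\epsilon\mathcal A\epsilon,\tau)$. It is absolutely almost simple of
$F$-rank $\geqslant 2$, and its type is $B_l$ with $l\geqslant2$, or $C_l$ or
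$D_l$ with $l\geqslant 6$.

By the arithmeticity theorem of Margulis \cite[Ch.~IX]{Margulis}, there are a
number field $K$, a place $v_0$ with $K_{v_0}\simeq F$, and a $K$-form of $H$,
such that the given lattice of $H_F$ is commensurable with an arithmetic
subgroup of this form. By the classification of classical groups
\cite[\S2.3]{PR}, the form is $G(W)$ for a regular module $W$ over an algebra
$D$ as in \S\ref{S:prelim}, with involution of the first kind and
$d\leqslant 2$. (Skew-hermitian forms over a quaternion algebra become
hermitian after a change of involution. Alternating forms correspond to
hermitian forms over $M_2(K)$.)

The $F$-isomorphism $G(W)\simeq H$ is induced by an isomorphism of algebras
with involution $\mathrm{End}_{D_F}(W_F)\simeq\epsilon\mathcal A\epsilon$
\cite[\S26]{KMRT}. Set
\[
V=\mathcal A\epsilon\otimes_{\epsilon\mathcal A\epsilon}W_F,\qquad
(\alpha\otimes w\,|\,\alpha'\otimes w')=(w\,|\,\tau(\alpha)\alpha'w').
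\]
By Morita theory, $V$ is a nondegenerate hermitian $D_F$-module containing
$W_F$, and its endomorphism algebra with the adjoint involution is
$(\mathcal A,\tau)$. So the pair $(G,H)$ is identified with $(G(V),G(W_F))$,
and $W$ is full for the given discrete group.

If $\mathrm{rank}_F\,H\geqslant6$, then $i_F(W)\geqslant3$ because
$d\leqslant2$, and (B1) holds. Suppose instead that $H=\Spin(p,q)$ with
$p,q\geqslant 2$ and $p+q$ odd. Then $D=K$, the rank of $W$ is at least five,
and $i_F(W)\geqslant 2$. For groups of type $B_l$, $l\geqslant2$, and of
$S$-rank $\geqslant2$, the congruence kernel is central by the work of Kneser,
Rapinchuk and Tomanov (see \cite{Kneser,Tomanov} and \cite[\S9.5]{PR}). Since
the real Lie group $\Spin(p,q)$ is not simply connected, the congruence kernel
is trivial \cite[\S3.5 and Thms.~2, 3]{PrR}. So $W$ is congruence full, and
(B2) holds. In both cases Theorem~\ref{T:general} completes the proof.
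\end{proof}

\begin{remark}
The argument requires a lattice defined by a form in at least five variables
over $D$. It says nothing about lattices of type $A$ such as the norm one
groups of division algebras, which contain no elements of the kind produced in
Lemma~\ref{L:support}. For the remaining standard pairs with
$2\leqslant\mathrm{rank}_F\,H\leqslant5$, it covers only the lattices
satisfying (B1) or (B2).
\end{remark}

\begin{thebibliography}{99}

\bibitem{BM} Y.~Benoist and S.~Miquel, \emph{Arithmeticity of discrete
subgroups containing horospherical lattices}, Duke Math. J. \textbf{169}
(2020), 1485--1539.

\bibitem{Bor85} M.~Borovoi, \emph{Abstract simplicity of some simple
anisotropic algebraic groups over number fields}, Soviet Math. Dokl.
\textbf{32} (1985), 191--193.

\bibitem{Bor93} M.~Borovoi, \emph{Abelianization of the second nonabelian
Galois cohomology}, Duke Math. J. \textbf{72} (1993), 217--239.

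\bibitem{CV} I.~Chatterji and T.~N.~Venkataramana, \emph{Discrete linear groups
containing arithmetic groups}, arXiv:0905.1813.

\bibitem{DGK} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Combination
theorems in convex projective geometry}, arXiv:2407.09439.

\bibitem{ER} I.~V.~Erovenko and A.~S.~Rapinchuk, \emph{Bounded generation of
$S$-arithmetic subgroups of isotropic orthogonal groups over number fields},
J. Number Theory \textbf{119} (2006), 28--48.

\bibitem{First} U.~A.~First, \emph{Witt's extension theorem for quadratic
spaces over semiperfect rings}, J. Pure Appl. Algebra \textbf{219} (2015),
5673--5696.

\bibitem{Fisher} D.~Fisher, \emph{Superrigidity, arithmeticity, normal
subgroups: results, ramifications and directions}, arXiv:2003.02956.

\bibitem{Kneser} M.~Kneser, \emph{Normalteiler ganzzahliger Spingruppen},
J. Reine Angew. Math. \textbf{311/312} (1979), 191--214.

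\bibitem{KMRT} M.-A.~Knus, A.~Merkurjev, M.~Rost and J.-P.~Tignol, \emph{The
Book of Involutions}, Amer. Math. Soc., 1998.

\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete Subgroups of Semisimple Lie
Groups}, Springer, 1991.

\bibitem{Oh} H.~Oh, \emph{Discrete subgroups generated by lattices in opposite
horospherical subgroups}, J. Algebra \textbf{203} (1998), 621--676.

\bibitem{PR} V.~P.~Platonov and A.~S.~Rapinchuk, \emph{Algebraic Groups and
Number Theory}, Academic Press, 1994.

\bibitem{PrR} G.~Prasad and A.~S.~Rapinchuk, \emph{Developments on the
congruence subgroup problem after the work of Bass, Milnor and Serre},
arXiv:0809.1622.

\bibitem{Ratner} M.~Ratner, \emph{Raghunathan's topological conjecture and
distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem{Tomanov} G.~Tomanov, \emph{On the congruence-subgroup problem for some
anisotropic algebraic groups over number fields}, J. Reine Angew. Math.
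\textbf{402} (1989), 138--152.

\bibitem{Ven} T.~N.~Venkataramana, \emph{On Zariski dense subgroups of
arithmetic groups}, J. Algebra \textbf{108} (1987), 325--339.

\end{thebibliography}

\end{document}
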